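\documentclass[12pt]{amsart}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Long intervals emptied by a sieve]{Long intervals emptied by a sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For distinct integers $h_1,\dots,h_k$ with $k\ge2$, we construct
$y(\log y)^{2k-o(1)}$ consecutive integers $n$ for which
$(n+h_1)\cdots(n+h_k)$ has a prime factor $\le y$. This is the length
predicted by the heuristic of Maier and Pomerance. For $k=1$ we reach their
length $y(\log y)^2$ when the primes up to $\exp((\log\log y)^6)$ may be used
twice. We also answer a question of Erd\H os in a strong form: for any $A$ and
large $y$, one residue class for each prime $\le y$ suffices to cover every
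positive integer up to $y(\log\log y)^A$ twice.
\end{abstract}

\maketitle

\section{Introduction}

When the interval $[1,x]$ is sifted by the primes up to $y\le\sqrt x$, the
number $\Phi(x,y)$ of survivors has order $x/\log y$. Fan and Pomerance
\cite{FP} gave the explicit bound $\Phi(x,y)<.6x/\log y$ for $y\ge3$. Much less
is known once the interval is moved away from the origin, and the basic
question is then how long it can be while having no survivors at all. Let
$J(y)$ be the largest number of consecutive integers that each have a prime
factor $\le y$. By the Chinese remainder theorem, $J(y)$ is also the largest
integer $x$ such that $1,\dots,x$ can be covered by one residue class for each
prime $p\le y$. We write $\log_j$ for the $j$-fold logarithm.

\medskip
\noindent{\bf Theorem A}. {\it For large $y$, we have
$y\log y/\log_3y\ll J(y)\ll y^2$.}
\medskip

The upper bound is due to Iwaniec \cite{I}, and the recent preprint \cite{O}
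improves it by logarithmic factors. The lower bound comes from the ``tilted
sieve'' of GPT-5.6 Sol, for which see Freiberg \cite{Fr}. It improves on the
bounds of Rankin \cite{R} and of Ford, Green, Konyagin, Maynard and Tao
\cite{FGKMT}. All three have the shape $y(\log y)^{1+o(1)}$, while Maier and
Pomerance \cite{MP} conjectured that the truth is $y(\log y)^{2+o(1)}$.

The same question arises for the sieve attached to prime $k$-tuples. For a set
$\cH$ of $k$ integers, let $J_\cH(y)$ be the largest number of consecutive
integers $n$ for which $\prod_{h\in\cH}(n+h)$ has a prime factor $\le y$. (It
is infinite if $\cH$ meets every class modulo such a prime.) The case of pairs
is considered in \cite{ZM}; a bound $J_{\{0,2\}}(y)<y^2/2$ would give
infinitely many twin primes.

The Erd\H os--Rankin construction leaves a set of density
$(\log y)^{-2k+o(1)}$, and removing its members with one large prime apiece
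gives $J_\cH(y)\ge y(\log y)^{2k-1-o(1)}$. The heuristic of Maier and Pomerance
is that the best class modulo a large prime should remove
$(\log y)^{1+o(1)}$ members, and no more. This predicts the exponent $2k$. We
attain it for every $k\ge2$.

\begin{theorem}\label{th:tuple}
Let $\cH$ be a set of $k\ge2$ integers. For all large $y$,
\[
J_\cH(y)\ge\left\lfloor\frac{y(\log y)^{2k}}{(\log_2y)^{2k+3}}\right\rfloor.
\]
\end{theorem}

When $k=1$ the proof needs $y^{o(1)}$ extra congruences.

\begin{theorem}\label{th:extra}
For all large $y$, the integers in $[1,y(\log y)^2]$ can be covered using one
residue class for each prime $p\le y$, together with a second class for each
prime $p\le\exp((\log_2y)^6)$.
\end{theorem}

The second classes change the density of the sifted set only by a power of
$\log_2y$, so this sieve still has dimension one.

Our last theorem uses exactly one class for each prime. Erd\H os (see \cite{E}
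and \cite[Problem 689]{B}) asked whether such classes, for $p\le y$, can cover
every integer in $[1,y]$ twice. The question is repeated by Green
\cite[Problem 45]{G}. We recall that solutions for the interval $[1,y]$ were
proposed in 2026 in the discussion at \cite{B}, including one by Chojecki that
rests on the theory of linear equations in primes. We have not checked these
and do not use them. We show that a much longer interval can be covered twice.

\begin{theorem}\label{th:twice}
For all large $y$ there are residue classes $a_p\bmod p$, one for each prime
$p\le y$, such that every positive integer up to
\[
y(\log_2y)^{(\log_4y)/100}
\]
lies in at least two of them.
\end{theorem}

We have not been able to remove the second classes from Theorem
\ref{th:extra}, so we do not improve Theorem A itself. Nor do we prove any
upper bound, or obtain a threefold covering of $[1,y]$.

The proofs begin by sifting with random classes for the small primes. A class
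for a large prime is then chosen from among those in which a prescribed set has
survived intact, with weight the reciprocal of the probability of that event.
This weighting comes from \cite{FGKMT}. Its use on many scales at once, with the
smallest primes conditioned on, is due to Ford, Konyagin, Maynard, Pomerance
and Tao \cite{FKMPT}. Cutting a class into blocks is how the tilted sieve
treats composite numbers \cite{Fr}.

For Theorems \ref{th:tuple} and \ref{th:extra}, our point is that blocks can
cover a completely arbitrary set once the random sieve is slightly stronger than
that of Eratosthenes. So no lower bound for prime tuples is needed. For
Theorem \ref{th:twice}, we sum over enough scales to cover the interval without
the primes between $y^{90/\log_3y}$ and $y/\log y$. These primes are then free
to supply the second covering.

\section{A correlation lemma}

Throughout, $y$ is large and $\ell,p,q$ denote primes. We put $L=\log y$ and
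$L_j=\log_jy$. Implied constants may depend on $\cH$.

Fix a set $\cH$ of $k\ge1$ integers, and let $4\le w\le z\le y$, with $w$
larger than the diameter of $\cH$. For each prime $\ell\in(w,z]$ suppose we are
given a nonempty set $\cH_\ell\subseteq\cH$, and choose $b_\ell\bmod\ell$
uniformly and independently at random. An integer $n$ \emph{survives} if
$n+h\not\equiv b_\ell\pmod\ell$ for all these $\ell$ and all $h\in\cH_\ell$.
This has probability
\[
\sigma=\prod_{w<\ell\le z}\left(1-\frac{|\cH_\ell|}\ell\right).
\]
For a finite set $e$ of integers, let $s(e)$ be the probability that all of its
members survive. Put $W(e)=1/s(e)$ if they do, and $W(e)=0$ if not. In
particular, $W(\emptyset)=1$. Let $\E_v$ denote expectation conditional on the
survival of $v$. Finally, let
\[
g(t)=\sum_{\substack{w<\ell\le z\\ \ell\mid t}}\frac1\ell,\qquad
\Gamma(e,e')=\sum_{n\in e,\,n'\in e'}\ \sum_{h,h'\in\cH}g(n+h-n'-h').
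\]

\begin{lemma}\label{lem:corr}
Suppose that $|e|,|e'|\le K$ and $w\ge4kK$. Then $W(e)\le\exp(2kKL_2)$, and
\[
\E W(e)=1,\qquad \E\big[W(e)W(e')\big]\le\exp(2\Gamma(e,e')).
\]
If $v\in e\cap e'$, then $\E_v[\sigma W(e)]=1$ and
\[
\E_v\big[\sigma^2W(e)W(e')\big]\le
\exp\big(2\Gamma(e\setminus\{v\},e'\setminus\{v\})\big).
\]
\end{lemma}

\begin{proof}
The set $e$ forbids at most $kK\le\ell/4$ values of $b_\ell$. Since
$\sum_{w<\ell\le z}1/\ell\le L_2$, we have $s(e)\ge\exp(-2kKL_2)$. The two mean
values follow from the definition of $W$.

Let $f=\emptyset$ for the first correlation and $f=\{v\}$ for the second. In
both cases the quantity to be bounded is $s(e\cup e')s(f)/(s(e)s(e'))$. Fix
$\ell$, and let $t$ be the number of values of $b_\ell$ that $f$ allows. Among
these, suppose that $e$ forbids $a$, that $e'$ forbids $a'$, and that $c$ are
forbidden by both. The factor at $\ell$ is
\[
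\frac{(t-a-a'+c)t}{(t-a)(t-a')}\le1+\frac{ct}{(t-a)(t-a')}\le1+\frac{2c}\ell,
\]
as $t-a$ and $t-a'$ are at least $3\ell/4$. Each of the $c$ values gives a
solution of $n+h\equiv n'+h'\pmod\ell$ with $n\in e\setminus f$ and
$n'\in e'\setminus f$. Taking the product over $\ell$ gives the result.
\end{proof}

We also note that $t\le2(t-1)^2$ for $t\ge2$. So a random variable $Z$ of mean
$1$ satisfies
\begin{equation}\label{eq:tail}
\E\big[Z\mathbf 1_{Z>2}\big]\le2\Var Z.
\end{equation}

\section{When the sieve is strong: blocks}
\label{sec:blocks}

In this section and the next we take
\[
w=L^{2k+7},\qquad z=y^{1/L_2},\qquad \cP=\{p:y/4<p\le y/2\}.
\]

\begin{lemma}\label{lem:blocks}
Let $C$ be fixed, and let $Q$ be any set of integers in $[1,yL^{2k}]$. Suppose
that
\begin{equation}\label{eq:hyp}
\sigma\le\frac C{LL_2^2},\qquad \sigma|Q|\le\frac{Cy}{L_2^3}.
\end{equation}
Then we can choose the $b_\ell$, and classes $a_p\bmod p$ for $p\in\cP$, so that
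all but $O_C(y/L^4)$ of the surviving members of $Q$ lie in one of the classes
$a_p\bmod p$.
\end{lemma}

\begin{proof}
Let
\[
K=\left\lfloor\frac L{20kL_2}\right\rfloor,\qquad
N=\left\lceil\frac{|Q|}K+y\right\rceil,\qquad
\lambda=\frac{|\cP|}{\sigma N}.
\]
By \eqref{eq:hyp} we have $\sigma N\ll y/(LL_2^2)$, so that $\lambda\gg L_2^2$.

For each $p\in\cP$, partition $Q$ into \emph{blocks} of size at most $K$, each
lying in one class mod $p$. At most $|Q|/K+p$ blocks are needed, and we add
empty ones so that there are exactly $N$. The partitions are fixed before the
$b_\ell$ are chosen. By Lemma \ref{lem:corr}, each block has
$W(e)\le y^{1/10}$.

Say two sets $e,e'$ are \emph{adjacent} if $n+h=n'+h'$ for some $n\in e$,
$n'\in e'$ and $h,h'\in\cH$. When $0<|t|\le y^2$ we have $g(t)\le2L/w$. So if
$e,e'\subseteq Q$ have size at most $K$ and are not adjacent, then
\begin{equation}\label{eq:far}
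\Gamma(e,e')\le2k^2K^2L/w\le L^{-4}.
\end{equation}

We first consider the total weight for one prime. Let
\[
Z_p=\frac1N\sum_eW(e),
\]
where $e$ runs over the blocks for $p$. Then $\E Z_p=1$. The blocks are
disjoint, so each is adjacent to at most $k^2K$ blocks. For adjacent pairs we
use $\E[W(e)W(e')]\le y^{1/10}$, and for the rest we use Lemma \ref{lem:corr}
and \eqref{eq:far}. Thus
\begin{equation}\label{eq:varZ}
\Var Z_p\ll L^{-4}+Ky^{1/10}/N\ll L^{-4}.
\end{equation}

Next we consider the total weight at one integer. Let $S$ be the set of
surviving members of $Q$, so that $\E|S|=\sigma|Q|\le y$. For $v\in Q$, let
$e_p(v)$ be the block for $p$ containing $v$, and put
\[
D(v)=\frac1N\sum_{p\in\cP}W(e_p(v)),\qquad
D^*(v)=\frac1N\sum_{\substack{p\in\cP\\ Z_p>2}}W(e_p(v)).
\]
Then $D(v)/\lambda$ is the average of $\sigma W(e_p(v))$ over $p\in\cP$, and
$\E_vD(v)=\lambda$.

For a given $p$, there are at most $k^2K$ primes $p'\in\cP$ for which
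$e_p(v)\setminus\{v\}$ and $e_{p'}(v)\setminus\{v\}$ are adjacent. Indeed, the
integer $n'$ in the definition has at most $k^2K$ possible values. It also
determines $p'$, since $p'\mid n'-v$ and $0<|n'-v|<(y/4)^2$. Treating the two
kinds of pairs as before, we get
\[
\E_v\left(\frac{D(v)}\lambda-1\right)^2\ll
L^{-4}+\frac{Ky^{1/10}}{|\cP|}\ll L^{-4}.
\]
So the expected number of $v\in S$ with $D(v)<\lambda/2$ is $O(y/L^4)$.
Further, \eqref{eq:tail} and \eqref{eq:varZ} give
\[
\E\sum_{v\in S}D^*(v)\le K\sum_{p\in\cP}\E\big[Z_p\mathbf 1_{Z_p>2}\big]
\ll\frac y{L^4}.
\]
By Markov's inequality we may therefore fix the $b_\ell$ so that $|S|\ll y$ and
all but $O(y/L^4)$ members of $S$ satisfy
\begin{equation}\label{eq:goodv}
D(v)\ge\lambda/2,\qquad D^*(v)\le1.
\end{equation}

Now, independently for each $p$ with $Z_p\le2$, select at most one block,
taking $e$ with probability $W(e)/(2N)$. Let $a_p$ be a class containing the
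selected block, and let $a_p$ be arbitrary if no block is selected. An integer
$v$ satisfying \eqref{eq:goodv} is missed by all of these classes with
probability at most
\[
\exp\left(-\frac{D(v)-D^*(v)}2\right)\le\exp\left(\frac12-\frac\lambda4\right)
\le L^{-4}.
\]
Hence some selection misses only $O(y/L^4)$ members of $S$.
\end{proof}

\section{The Erd\H os--Rankin construction}

Let $\Psi(x,z)$ count the integers in $[1,x]$ with no prime factor $>z$. By
\cite{CEP}, for $z\ge(\log x)^2$ we have
\begin{equation}\label{eq:smooth}
\Psi(x,z)=xu^{-(1+o(1))u}\quad\hbox{as }u=\frac{\log x}{\log z}\to\infty.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:tuple}]
By translating, we may assume that $\min\cH=0$. Let $x=yL^{2k}/L_2^{2k+3}$. It
is enough to find classes $b_p\bmod p$ for $p\le y$ such that each $n\in[1,x]$
has $n+h\equiv b_p\pmod p$ for some $p\le y$ and $h\in\cH$. For if
$t\equiv-b_p\pmod p$ for all $p\le y$, the integers $t+n$ are as required.

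Put $b_p=0$ for $p\le w$ and for $z<p\le y/4$, and let $Q$ be the set of
$n\in[1,x]$ that remain. Let $n\in Q$ and $h\in\cH$. If $n+h$ has a prime factor
$q>z$, then $q>y/4$, so $(n+h)/q\le8L^{2k}<w$, and this forces $n+h=q$. Thus
each $n+h$ is either prime or free of prime factors $>z$.

By the upper bound sieve \cite[Theorem 5.7]{HR}, there are $O(x/L^k)$ integers
$n\le x$ with every $n+h$ prime. By \eqref{eq:smooth}, we have
$\Psi(2x,z)=xL^{-(1+o(1))L_3}$. Hence $|Q|\ll x/L^k$.

Take $\cH_\ell=\cH$ for all $\ell\in(w,z]$. Mertens' theorem gives
\[
\sigma\asymp\left(\frac{\log w}{\log z}\right)^k\asymp\frac{L_2^{2k}}{L^k}.
\]
The first condition in \eqref{eq:hyp} holds because $k\ge2$, and the second
holds by the choice of $x$. We apply Lemma \ref{lem:blocks} and put $b_p=a_p$
for $p\in\cP$. Only $O(y/L^4)$ integers remain, and we remove each with its own
prime from $(y/2,y]$.
\end{proof}

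\begin{proof}[Proof of Theorem \ref{th:extra}]
Let $x=yL^2$ and $\cH=\{0,1\}$, so that $w=L^{11}$. Remove the single class
$0\bmod p$ for $p\le w$ and for $z<p\le y/4$. As above, the set $Q$ of remaining
integers in $[1,x]$ has
\[
|Q|\le\pi(x)+\Psi(x,z)\ll yL.
\]
Take $\cH_\ell=\{0,1\}$ for $w<\ell\le\exp(L_2^6)$, and $\cH_\ell=\{0\}$ for
$\exp(L_2^6)<\ell\le z$. Then
\[
\sigma\asymp\frac{\log w}{\log z}\cdot\frac{\log w}{L_2^6}\asymp\frac1{LL_2^3},
\]
so \eqref{eq:hyp} holds. Lemma \ref{lem:blocks} and the primes in $(y/2,y]$
finish the covering. Only the primes $\ell\le\exp(L_2^6)$ have been given two
classes.
\end{proof}

\section{When the sieve is weak: many scales}
\label{sec:scales}

With one class for each prime, the first condition in \eqref{eq:hyp} fails. We
make up for this by using primes of many sizes, and by choosing their classes
to overlap very little. For the latter we need the following result of Ford,
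Green, Konyagin, Maynard and Tao.

\medskip
\noindent{\bf Theorem B}. {\it There is an absolute constant $C_0\ge1$ with the
following property. Let $m,r$ be positive integers, let $A=2rm+1$, and let
\begin{equation}\label{eq:delta}
0<\delta\le\big(2^{mA}C_0\exp(A)\big)^{-10^{m+2}}.
\end{equation}
Let $I_1,\dots,I_m$ be disjoint nonempty finite sets. For each $i$ in their
union, let $\mathbf e_i$ be a random subset of a finite set $V$, with
$|\mathbf e_i|\le r$. Suppose that for all $j$, all $i\in I_j$, and all
$v\in V$, $v'\in V\setminus\{v\}$,
\begin{equation}\label{eq:sparse}
\Prob(v\in\mathbf e_i)\le\frac\delta{|I_j|^{1/2}},\qquad
\sum_{i\in I_j}\Prob(v,v'\in\mathbf e_i)\le\delta,
\end{equation}
and
\begin{equation}\label{eq:degree}
\sum_{i\in I_j}\Prob(v\in\mathbf e_i)\ge2^{1-j}\log2.
\end{equation}
Then one can choose a possible value of each $\mathbf e_i$ so that their union
omits at most $2^{1-m}|V|$ members of $V$.}
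\medskip

When equality holds in \eqref{eq:degree}, this is \cite[Theorem 3]{FGKMT} with
$D=1$, $\kappa=2^{-m}$ and $P_j(v)=2^{-j}$, its conclusion being applied to
singletons. To reduce to that case, delete each $v$ from each $\mathbf e_i$
independently, with a suitable probability depending on $v$ and $j$.

For the rest of the paper, let
\[
x=yL_2^{L_4/100},\qquad u=L_3/90,\qquad z=y^{1/u},
\]
and let
\[
K_-=\exp(L_2^{1/10}),\quad K_+=\lceil\exp(L_2^{9/10})\rceil,\quad
\cP=\{p:x/K_+<p\le x/K_-\}.
\]
Note that $K_+=L^{o(1)}$ and $\cP\subseteq(y/L,y/2]$. In particular, a nonzero
integer in $[-x,x]$ has at most one prime factor in $\cP$. Choose
$b_\ell\bmod\ell$ uniformly and independently for \emph{all} primes
$\ell\le z$, and let $S$ be the set of integers in $[1,x]$ lying in none of
these classes. Then $\E|S|\ll xu/L$.

\begin{lemma}\label{lem:scales}
With probability $1-o(1)$, there are classes $a_p\bmod p$ for $p\in\cP$ that
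cover all but at most $y/(20L)$ members of $S$.
\end{lemma}

The proof occupies the rest of this section. Put
\[
m=\lceil L_3^2\rceil,\qquad \eta=L_2/K_-.
\]

\medskip
\noindent{\bf 5.1. The weights.}
\medskip

\noindent
For $p\in\cP$, let
\[
K_p=\lceil x/p\rceil,\qquad w_p=K_p^4,\qquad
\sigma_p=\prod_{w_p<\ell\le z}\left(1-\frac1\ell\right),\qquad
\lambda_p=\frac1{p\sigma_p}.
\]
Then $K_-\le K_p\le K_+$ and $\lambda_p\ll LK_+/x$. By Mertens' theorem and the
prime number theorem,
\[
\sum_{p\in\cP}\lambda_p\sim\sum_{p\in\cP}\frac{\log z}{4p\log(x/p)}
\sim\frac1{4u}\log\frac{\log K_+}{\log K_-}\sim\frac{L_3}{5u}=18.
\]
As $\sum_{j\ge1}2^{4-j}=16$, we may fix disjoint sets
$I_1,\dots,I_m\subseteq\cP$ with
\[
\lambda(I_j):=\sum_{p\in I_j}\lambda_p\ge2^{4-j}.
\]

Let $e(p,a)$ be the set of $n\in[1,x]$ with $n\equiv a\pmod p$ and
$n\not\equiv b_\ell\pmod\ell$ for all $\ell\le w_p$. It has at most $K_p$
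members. Let $W(p,a)$ be its weight in the sense of Lemma \ref{lem:corr}, for
$\cH=\{0\}$ and the primes in $(w_p,z]$. That lemma applies once we condition
on the $b_\ell$ with $\ell\le w_p$, and it gives
\begin{equation}\label{eq:Wsmall}
W(p,a)\le\exp(2K_+L_2)=y^{o(1)}.
\end{equation}
Define
\[
Z_p=\frac1p\sum_{a\bmod p}W(p,a),\quad
D_j(v)=\sum_{p\in I_j}\frac{W(p,v)}p,\quad
D^*(v)=\sum_{\substack{p\in\cP\\Z_p>2}}\frac{W(p,v)}p.
\]

\medskip
\noindent{\bf 5.2. Two variances.}
\medskip

\noindent
Here $w_p$ is much smaller than $L$, so the argument for \eqref{eq:far} is not
available. We bound $\Gamma$ on average instead. For $t\ne0$, let
\[
G(t)=\sum_{\ell\mid t}\ell^{-1/4},\qquad F(t)=\exp G(t).
\]
Expanding $F(t)=\prod_{\ell\mid t}(1+(\exp(\ell^{-1/4})-1))$ shows that
\begin{equation}\label{eq:Fmean}
\sum_{0<|t|\le x}F(t)\le
2x\prod_\ell\left(1+\frac{\exp(\ell^{-1/4})-1}\ell\right)\ll x.
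\end{equation}
If $w=K^4$ with $K\ge K_-$, then for $t\ne0$,
\[
K^2g(t)\le\sum_{\ell\mid t,\ \ell>w}\ell^{-1/2}\le G(t)/K_-.
\]
So if $e,e'$ are disjoint sets of size at most $K$, then for this $w$ we have
\begin{equation}\label{eq:T}
\exp(2\Gamma(e,e'))\le T^{2/K_-}
\end{equation}
whenever $T\ge1$ and $T\ge F(n-n')$ for all $n\in e$, $n'\in e'$.

We claim first that
\begin{equation}\label{eq:varZ2}
\E Z_p=1,\qquad\Var Z_p\ll\eta.
\end{equation}
The mean comes from Lemma \ref{lem:corr}. For distinct classes $a,a'$ mod $p$,
let $T(a,a')$ be the sum of $F(n-n')$ over all $n,n'\in[1,x]$ in these
respective classes. By \eqref{eq:Fmean},
\[
\frac1{p^2}\sum_{a\ne a'}T(a,a')\ll\frac{x^2}{p^2}\le K_+^2,
\]
so the left side is at most $L$. We use \eqref{eq:Wsmall} for the terms $a=a'$
of $\E Z_p^2$. For the others we use Lemma \ref{lem:corr}, \eqref{eq:T}, and
the concavity of $T^{2/K_-}$. This gives
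\[
\E Z_p^2\le y^{-1+o(1)}+L^{2/K_-}=1+O(\eta),
\]
which proves \eqref{eq:varZ2}.

Now fix $v\in[1,x]$, and let $\E_v$ denote expectation conditional on $v\in S$.
The $b_\ell$ are still independent under this condition. We claim that
\begin{equation}\label{eq:varD}
\E_v\left(\frac{D_j(v)}{\lambda(I_j)}-1\right)^2\ll\eta.
\end{equation}
Write $U_p=\sigma_pW(p,v)$ and $\mu_p=\lambda_p/\lambda(I_j)$ for $p\in I_j$.
Then $\E_vU_p=1$, the $\mu_p$ sum to $1$, and
\[
\frac{D_j(v)}{\lambda(I_j)}=\sum_{p\in I_j}\mu_pU_p,\qquad
\mu_p\ll\frac{2^mLK_+}x.
\]
By \eqref{eq:Wsmall}, the diagonal terms contribute at most $y^{-1+o(1)}$ to the
second moment.

For $p\ne p'$, let $T_v(p,p')$ be the sum of $F(n-n')$ over all
$n,n'\in[1,x]\setminus\{v\}$ with $n\equiv v\pmod p$ and
$n'\equiv v\pmod{p'}$. Here $n\ne n'$, since $pp'>x$. Suppose that
$w_p\le w_{p'}$, and factor $U_p=U'U''$, where $U'$ is the contribution of the
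primes in $(w_p,w_{p'}]$ and $U''$ that of the primes in $(w_{p'},z]$.
Conditioning on the $b_\ell$ with $\ell\le w_{p'}$ determines $U'$, $e(p,v)$ and
$e(p',v)$. By Lemma \ref{lem:corr} and \eqref{eq:T} with $K=K_{p'}$, the
conditional mean of $U''U_{p'}$ is at most $T_v(p,p')^{2/K_-}$. This bound is not
random, and $\E_vU'=1$, so
\[
\E_v[U_pU_{p'}]\le T_v(p,p')^{2/K_-}.
\]

For fixed $p'$ there are at most $K_+$ values of $n'$, and each $n\ne v$ occurs
for at most one $p$. So \eqref{eq:Fmean} gives
$\sum_{p\ne p'}T_v(p,p')\ll K_+x$ for each $p'$. Summing over both primes,
\[
\sum_{\substack{p,p'\in I_j\\p\ne p'}}\mu_p\mu_{p'}T_v(p,p')
\ll2^mK_+^2L=L^{1+o(1)}.
\]
By concavity again, the terms with $p\ne p'$ contribute at most
$L^{4/K_-}=1+O(\eta)$ to the second moment. This proves \eqref{eq:varD}.

\medskip
\noindent{\bf 5.3. Choosing the classes.}
\medskip

\noindent
Let $V$ be the set of $v\in S$ with $D^*(v)\le2^{-m}$ and $D_j(v)\ge2^{3-j}$ for
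all $j\le m$. By \eqref{eq:varD}, given $v\in S$, the conditions on the $D_j(v)$
fail with probability $O(m\eta)$. By \eqref{eq:tail} and \eqref{eq:varZ2},
\[
\E\sum_{v\in S}D^*(v)\le\sum_{p\in\cP}K_p\,\E\big[Z_p\mathbf 1_{Z_p>2}\big]
\ll\eta\sum_{p\in\cP}\frac xp\ll\frac{\eta xL_2}L.
\]
Therefore
\[
\E\big[|S\setminus V|+2^{1-m}|S|\big]\ll
\big(m\eta u+2^m\eta L_2+2^{-m}u\big)\frac xL.
\]
This is $o(y/L)$, because $\log(x/y)=o(L_3^2)$, $m\sim L_3^2$, and
$\log(1/\eta)\sim L_2^{1/10}$. So with probability $1-o(1)$,
\begin{equation}\label{eq:left}
|S\setminus V|+2^{1-m}|S|\le y/(20L).
\end{equation}

Fix any choice of the $b_\ell$ for which \eqref{eq:left} holds. If $Z_p\le2$,
select the class $a$ with probability $W(p,a)/(2p)$ and put
$\mathbf e_p=e(p,a)\cap V$. With the remaining probability, and always when
$Z_p>2$, put $\mathbf e_p=\emptyset$.

We apply Theorem B with $r=K_+$ and $\delta=y^{-1/3}$. Since $10^m$ and $r$ are
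both $L^{o(1)}$, the right side of \eqref{eq:delta} is $\exp(-L^{o(1)})$, so
\eqref{eq:delta} holds. By \eqref{eq:Wsmall} we have
$\Prob(v\in\mathbf e_p)\le y^{-1+o(1)}$. Also $|I_j|\le y$, and at most one
$p\in\cP$ divides $v-v'$, so \eqref{eq:sparse} holds. Finally, for $v\in V$,
\[
\sum_{p\in I_j}\Prob(v\in\mathbf e_p)\ge\frac{D_j(v)-D^*(v)}2\ge2^{1-j},
\]
which gives \eqref{eq:degree}. Each possible value of $\mathbf e_p$ lies in one
class mod $p$. So there are classes $a_p\bmod p$ covering all but $2^{1-m}|V|$
members of $V$. In view of \eqref{eq:left}, Lemma \ref{lem:scales} follows.
\qed

\section{Covering twice}

We now prove Theorem \ref{th:twice}, keeping the notation of Section
\ref{sec:scales}. Take $a_\ell=b_\ell$ for $\ell\le z$, and $a_q=0$ for
$z<q\le x/K_+$. Let $\mathcal E$ be the set of integers in $[1,x]$ with no prime
factor in $(z,x/K_+]$. By \eqref{eq:smooth} and Mertens' theorem,
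\[
|\mathcal E|\le\Psi(x,z)+\sum_{x/K_+<q\le x}\frac xq
\ll xL_2^{-(1/90+o(1))L_4}+\frac{xL_2}L\ll\frac y{L_2^2}.
\]
A given integer lies in at most one of the classes $b_\ell\bmod\ell$ with
probability
\[
\prod_{\ell\le z}\left(1-\frac1\ell\right)\cdot
\left(1+\sum_{\ell\le z}\frac1{\ell-1}\right)\ll\frac{uL_2}L.
\]
So the expected number of members of $\mathcal E$ with this property is
$o(y/L)$. We may thus fix the $b_\ell$ so that there are at most $y/(20L)$ of
them, and so that the conclusion of Lemma \ref{lem:scales} holds as well. Choose
$a_p$ for $p\in\cP$ as in that lemma.

The two exceptional sets together contain at most $y/(10L)$ integers. Let $n$ be
any other integer in $[1,x]$. If $n\in\mathcal E$, it lies in two of the classes
for the primes $\ell\le z$. If $n\notin\mathcal E$, it lies in $0\bmod q$ for
some $q\in(z,x/K_+]$, and by Lemma \ref{lem:scales} it also lies in the class of
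some $\ell\le z$ or some $p\in\cP$. In both cases $n$ is covered twice.

The primes in $(y/2,y]$ have not been used, and there are more than $y/(5L)$ of
them. Assign two of them to each exceptional integer, choosing their classes to
contain it, and give arbitrary classes to any primes left over. Every integer in
$[1,x]$ is now covered twice, which proves Theorem \ref{th:twice}. \qed

\end{document}
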